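\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand\P{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\N{\mathbb{N}}
\newcommand\T{\mathbb{T}}
\newcommand\F{\mathbb{F}}
\newcommand\I{\mathcal{I}}
\newcommand\Tor{\mathcal{T}}
\newcommand\conj{\mathcal{C}}
\newcommand\eps{\varepsilon}
\newcommand\dist{\operatorname{dist}}
\newcommand\defect{\operatorname{def}}

\begin{document}

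\title[Correlations without integer embeddings]{Polynomial phases of bounded modulus and the inverse problem for correlations without integer embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a distribution on a product of $k$ finite alphabets whose support satisfies no non-trivial linear equation over the integers. We show that if bounded functions $f_1,\ldots,f_k$ of $n$ variables have non-negligible correlation under $\mu^{\otimes n}$, then each of them correlates with a function of bounded degree times a polynomial phase $e(P/Q)$. Here $P$ has degree at most $k-2$, and the modulus $Q$ depends only on the support of $\mu$. This carries the inverse theory of the Gowers norms over finite fields to configurations with no group structure. The hypothesis on $\mu$ is necessary. The result was known for $k=3$, and for supports that satisfy no equation over any abelian group. The proof uses a correspondence principle for cubes with infinitesimal noise, and gives no effective bounds.
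\end{abstract}

\maketitle

\section{Introduction}

\subsection{The inverse problem for $k$-wise correlations}

Let $k\geq 3$, let $\Sigma_1,\ldots,\Sigma_k$ be finite sets, and let $\mu$ be a probability distribution on $\Sigma_1\times\cdots\times\Sigma_k$ whose marginals $\mu_i$ have full support. Let $S$ be the support of $\mu$. We write a point $x\in S^n$ as $(x_1,\ldots,x_k)$ with $x_i\in\Sigma_i^n$. For functions $f_i:\Sigma_i^n\to\C$ we put
$$\Lambda(f_1,\ldots,f_k):=\E_{x\sim\mu^{\otimes n}}f_1(x_1)\cdots f_k(x_k).$$
The inverse problem asks which bounded functions can make $\Lambda$ large.

When $\mu$ is uniform on the $d$-dimensional parallelepipeds of $\F_p$, this is the inverse problem for the Gowers norm $U^d(\F_p^n)$. Its answer, that the functions correlate with polynomial phases, is due to Bergelson, Tao and Ziegler \cite{BTZ}, \cite{TZ}, \cite{TZ2}; see \cite{JST2} for groups of bounded exponent and \cite{Mil} for quasipolynomial bounds in high characteristic. For general $\mu$ the problem was raised by Bhangale, Khot and Minzer in their study of satisfiable constraint satisfaction problems \cite{BKM1}, \cite{BKM4}, and it is the main question of the survey \cite{Minzer}. The alphabets now have no algebraic structure, so any group that appears in the answer has to be extracted from $S$.

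\begin{definition}[Embeddings]\label{emb}
An \emph{embedding} of $\mu$ in an abelian group $A$ is a tuple of maps $\sigma_i:\Sigma_i\to A$ with $\sigma_1(a_1)+\cdots+\sigma_k(a_k)=0$ for all $a\in S$. It is \emph{trivial} if every $\sigma_i$ is constant. For $a\in S$ let $[a]:=\mathbf e_{a_1}+\cdots+\mathbf e_{a_k}\in\bigoplus_i\Z^{\Sigma_i}$, and let $H$ be the quotient of $\bigoplus_i\Z^{\Sigma_i}$ by the vectors $[a]$. Every embedding factors through $H$. Thus $\mu$ has no non-trivial embedding in $\Z$ if and only if all the differences $\mathbf e_b-\mathbf e_{b'}$, with $b,b'$ in the same alphabet, have finite order in $H$. In that case the least common multiple of these orders is the \emph{exponent} of $\mu$.
\end{definition}

\begin{definition}[Degree]
A function from $\Sigma^n$ to an abelian group is a \emph{polynomial of degree at most $d$} if it is a sum of functions that each depend on at most $d$ coordinates.
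\end{definition}

Write $e(\theta):=e^{2\pi i\theta}$. Our main result is the following.

\begin{theorem}[Inverse theorem without integer embeddings]\label{main}
Suppose that $\mu$ has no non-trivial embedding in $\Z$. Let $q$ be its exponent, and let $Q:=q^{(k-1)(k-2)/2}$. For every $\eps>0$ there exist $\delta>0$ and $D\in\N$, depending only on $\mu$ and $\eps$, with the following property. If $n\geq1$ and $f_i:\Sigma_i^n\to\C$ are $1$-bounded functions with $|\Lambda(f_1,\ldots,f_k)|\geq\eps$, then there are a polynomial $P:\Sigma_1^n\to\Z/Q\Z$ of degree at most $k-2$, and a polynomial $L:\Sigma_1^n\to\C$ of degree at most $D$ with $\|L\|_{2}\leq1$, such that
$$\big|\E_{x\sim\mu_1^{\otimes n}}f_1(x)\,L(x)\,e(P(x)/Q)\big|\geq\delta.$$
\end{theorem}

By symmetry the same holds for each $f_i$. Neither the modulus $Q$ nor the degree of $P$ depends on $\eps$.

\begin{remark}
For $k=3$, a theorem of this form is due to Bhangale, Khot and Minzer \cite{BKM4}. Bhangale, Khot, Liu and Minzer \cite{BKLM6} extended it to all pairwise-connected distributions on triples, with product functions in place of $e(P/Q)$. For $q=1$ the phase disappears, and we recover the qualitative form of the main theorem of \cite{BKLM7}, which extends work of Mossel \cite{Mossel}. These earlier results are effective, and the phases in them are linear. To our knowledge the general case $k\geq4$, $q>1$, in which phases of higher degree occur, has not been settled in the literature.
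\end{remark}

\begin{example}[Restricted progressions]
Let $p\geq k$ be prime, and let $\mu$ be any distribution with support $\{(x+ja)_{0\leq j<k}:x\in\F_p,\ 0\leq a<k\}$. If $\tau$ is the unit shift, an embedding satisfies $\sum_j\tau^{ja}\sigma_j=0$ for $0\leq a<k$, so every $\sigma_j$ is annihilated by the Vandermonde determinant $\prod_{i<i'}(\tau^{i'}-\tau^i)$. In $\Z[\tau]/(\tau^p-1)$ each factor divides $\tau-1$, and $(\tau-1)^2$ divides $p(\tau-1)$. Hence $q$ is a power of $p$, and $e(P/Q)$ is a phase polynomial on $\F_p^n$, in the sense of \cite{TZ}, of degree $O_{p,k}(1)$. So $k$-term progressions with difference in $\{0,\ldots,k-1\}^n$ are governed by phase polynomials and functions of low degree. For the Gowers norms themselves, Theorem \ref{main} gives less than \cite{TZ2}, because of the factor $L$ and the larger degree.
\end{example}

\begin{remark}[The hypothesis is necessary]
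Suppose that $\sigma$ is an embedding in $\Z$ with $\sigma_1(a)\neq\sigma_1(b)$, and fix any modulus $Q$. Choose a prime $\ell$ not dividing $Q(\sigma_1(a)-\sigma_1(b))$, and put $f_i(x):=e(\sum_m\sigma_i(x(m))/\ell)$. Then $\Lambda(f_1,\ldots,f_k)=1$. Let $P$ have bounded degree and let $g:=f_1e(P/Q)$. Fix $t>0$, and freeze each coordinate with probability $1-t$. After further conditioning, with high probability $\gg n$ of the live coordinates are uniform on $\{a,b\}$ and the rest are fixed. The average of $g$ is then exponentially small, by the estimate of Bourgain \cite{Bou}, \cite{GRS} for sums with coprime moduli. So the noise stability of $g$ at every fixed rate is $o(1)$, and $g$ has correlation $o(1)$ with every $L$ as in the theorem.
\end{remark}

The proof has four ingredients:
\begin{itemize}
\item the structure theorem of Candela and Szegedy for cubic couplings (Theorem \ref{cs});
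\item a correspondence principle that produces cubic couplings from functions on product spaces (Sections \ref{sampling} and \ref{corr});
\item a torsion theorem for the resulting nilspaces (Section \ref{torsion});
\item a local testability theorem on product spaces (Theorem \ref{test}).
\end{itemize}
The plan of sampling directions, applying a measure-theoretic structure theorem and returning by local testability is that of Tao and Ziegler \cite{TZ}. The third ingredient is the heart of the paper. For actions of $\F_p^\omega$, and of other groups of bounded exponent, the torsion of the structure groups is inherited from the acting group \cite{BTZ}, \cite{JST}. Here there is no acting group, and a change of letter cannot be repeated in the same coordinate. We use the linear relation of Definition \ref{emb} to show that the structure groups attached to the $k$ functions are independent up to $q$-torsion. We then deduce that the relevant functions are periodic along every polynomial sequence.

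\subsection{The structure theorem for cubic couplings}

A \emph{cube morphism} $\{0,1\}^d\to\{0,1\}^{d'}$ is the restriction of an affine map $\Z^d\to\Z^{d'}$.

\begin{definition}[Cubic coupling]\cite{CS}
A \emph{cubic coupling} on a standard probability space $(K,\lambda)$ is a sequence of probability measures $\lambda^{[d]}$ on $K^{\{0,1\}^d}$, with $\lambda^{[0]}=\lambda$, satisfying the following axioms.
\begin{itemize}
\item (Consistency) Restriction along an injective cube morphism $\{0,1\}^d\to\{0,1\}^{d'}$ sends $\lambda^{[d']}$ to $\lambda^{[d]}$.
\item (Ergodicity) $\lambda^{[1]}=\lambda\times\lambda$.
\item (Conditional independence) Under $\lambda^{[d]}$, two intersecting faces of codimension one are conditionally independent given their intersection.
\end{itemize}
We put $\|G\|_{U^d}^{2^d}:=\int\prod_\omega\conj^{|\omega|}G(c(\omega))\,d\lambda^{[d]}(c)$, where $\conj$ is complex conjugation. These seminorms satisfy the Gowers--Cauchy--Schwarz inequality.
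\end{definition}

\begin{theorem}[Structure of cubic couplings]\label{cs}\cite[Theorems 1.1, 4.2]{CS}
For every cubic coupling and every $s\geq1$ there are an $s$-step compact nilspace $X$ and a measurable map $\gamma:K\to X$ such that $\gamma$ sends each $\lambda^{[d]}$ to the Haar measure on the $d$-cubes of $X$, and $\|G\|_{U^{s+1}}=0$ for every bounded $G$ with $\E(G|\gamma)=0$.
\end{theorem}

We call $\gamma$ the \emph{nilspace factor}. Our use of this theorem and of ultraproducts makes $\delta$ and $D$ ineffective.

\section{Notation}

We write $X\ll Y$ or $X=O(Y)$ for $|X|\leq CY$, where $C$ is independent of $n$. We put $\T:=\R/\Z$, and $|\theta|$ is the distance from $\theta\in\T$ to $0$. Throughout, $\mu$, $q$, $Q$ are as in Theorem \ref{main}, and $s:=k-2$ except in the appendix. Thus $Q=q^{s(s+1)/2}$.

\subsection{Product spaces}
Let $\nu$ be a probability measure of full support on a finite set $\Sigma$, and give $\Sigma^n$ the product measure. A random subset of $[n]$ has \emph{density} $t$ if it contains each element independently with probability $t$. The noise operator $T_t$ resamples the coordinates in such a set. It multiplies the part of degree $r$ in the Efron--Stein decomposition by $(1-t)^r$. By hypercontractivity \cite[Chapter 10]{OD}, for each $t>0$ there is $p=p(t,\nu)\in(1,2)$ with
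\begin{equation}\label{hyp}
\langle g,T_tg\rangle\leq\|g\|_p^2\quad\text{for all $n$ and $g$}.
\end{equation}

Fix a non-principal ultrafilter on $\N$ and a sequence $(n_m)$. Let $\Omega$ be the ultraproduct of the spaces $\Sigma^{n_m}$, with its Loeb measure. An \emph{internal} object is an ultraproduct of objects on these spaces, and we drop the index $m$. Averages of bounded internal functions are replaced by their limits along the ultrafilter. Every bounded measurable function on $\Omega$ agrees almost everywhere with the standard part of a bounded internal function. Parameters such as $t$, $\eta$, $M$ never depend on $m$.

As $t\downarrow0$, the operators $T_t$ on $L^2(\Omega)$ increase, and so converge strongly. Since $T_tT_{t'}=T_{t+t'-tt'}$, the limit is a Markov projection, hence the conditional expectation onto a $\sigma$-algebra $\I$. We call $\I$-measurable sets and functions \emph{stable}. For bounded internal stable $g$, the part of $g$ of degree greater than $D$ tends to $0$ in $L^2$ as $D\to\infty$.

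\subsection{Nilspaces}
We need the following facts about an $s$-step compact nilspace $X$; see \cite{ACS}, \cite{Can1}, \cite{Can2}.

\smallskip
(N1) $X$ has closed sets of cubes $C^d(X)\subset X^{\{0,1\}^d}$, preserved by composition with cube morphisms. There is a tower of nilspace factors $X=X^{(s)}\to\cdots\to X^{(0)}=\{\mathrm{pt}\}$, in which $X^{(j)}$ is a principal bundle over $X^{(j-1)}$ with compact abelian group $Z_j(X)$. The $d$-cubes of $X^{(j)}$ above a given cube of $X^{(j-1)}$ form one orbit of the group of maps $\{0,1\}^d\to Z_j(X)$ whose alternating sums vanish on all $(j+1)$-dimensional faces. Each vertex of a $(j+1)$-cube of $X^{(j)}$ is a continuous function of the other vertices.

\smallskip
(N2) A \emph{morphism} $p:Y\to X$ is a continuous map preserving cubes. It induces morphisms $Y^{(j)}\to X^{(j)}$, which are equivariant with respect to continuous homomorphisms $Z_j(p):Z_j(Y)\to Z_j(X)$. It is a \emph{fibration} if these homomorphisms are all surjective.

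\smallskip
(N3) The Haar measure on $C^d(X^{(j)})$ is the unique lift of that on $C^d(X^{(j-1)})$ which is invariant under the group in (N1). These measures have full support and form a cubic coupling. The Haar measure on $C^d(X)$ disintegrates continuously over the vertex $0$, and under each conditional measure every other vertex is Haar distributed \cite[\S2.2]{Can2}.

\smallskip
(N4) $X$ has \emph{finite rank} if every $Z_j(X)$ is a Lie group. Up to isomorphism there are countably many such nilspaces, and every $X$ is an inverse limit of them along fibrations \cite[\S\S2.6, 2.7]{Can2}. If $X$ has finite rank, there is a continuous fibration $\varphi:W\to X$, where $W=W_1\times\cdots\times W_s$ and $W_j=\Z^{a_j}\times\R^{b_j}$ \cite[Theorem 6.2]{CGS}. The cubes of $W$ are the maps whose $j^{\mathrm{th}}$ component has vanishing alternating sums on $(j+1)$-dimensional faces, and $Z_j(W)=W_j$.

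\smallskip
Let $\chi:Z_j(X)\to\T$ be a character. A \emph{$\chi$-coordinate} is a Borel map $\theta:X^{(j)}\to\T$ with $\theta(x+z)=\theta(x)+\chi(z)$. One exists because the bundle has a Borel section.

\begin{lemma}[Coordinates]\label{coord}
Let $\theta$ be a $\chi$-coordinate.
\begin{itemize}
\item[(i)] The alternating sum of $\theta$ over a $(j+1)$-cube is a Borel function of the image of that cube in $X^{(j-1)}$.
\item[(ii)] $\|e(\theta)\|_{U^j}=0$ if and only if $\chi\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from (N1). The Haar measure on $C^j(X^{(j)})$ is invariant under the action of $Z_j(X)$ at a single vertex, so the norm vanishes when $\chi\neq0$. If $\chi=0$, then $e(\theta)$ lives on $X^{(j-1)}$, so its value at one vertex of a $j$-cube is a function of the other vertices. If its norm were zero, the Gowers--Cauchy--Schwarz inequality would make it orthogonal to all such functions, and hence to itself.
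\end{proof}

\section{Sampling of cubes}\label{sampling}

\begin{definition}[Random cubes]
Let $t_1,\ldots,t_d>0$ have sum at most $1$. Independently for each coordinate, put it in $I_j$ with probability $t_j$, and in none of these sets with the remaining probability. Choose $x,y\in\Sigma^n$ independently. For $\omega\in\{0,1\}^d$, let $x^\omega$ agree with $y$ on $\bigcup_{j:\omega_j=1}I_j$ and with $x$ elsewhere. We call $(x^\omega)$ a \emph{random cube} with \emph{rates} $t_j$, and call $(I_j,y|_{I_j})$ its $j^{\mathrm{th}}$ \emph{direction}. When all rates equal $t$ we put
$$\|f\|_{d,t}^{2^d}:=\E\prod_\omega\conj^{|\omega|}f(x^\omega).$$
For $\psi$ with values in an abelian group we write $\partial^d\psi:=\sum_\omega(-1)^{|\omega|}\psi(x^\omega)$.
\end{definition}

The law of a random cube is invariant under reflections of $\{0,1\}^d$. Its restriction along an injective cube morphism is again a random cube, whose rates are sums of the original ones.

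\begin{lemma}[Monotonicity]\label{mono}
The average $\E\prod_\omega\conj^{|\omega|}f(x^\omega)$ is non-negative and is non-increasing in each rate. This remains true if the rates may depend on the coordinate and may vanish.
\end{lemma}

\begin{proof}
Condition on the sets $I_{j'}$ with $j'\neq j$, and on $x,y$ in these sets. The average becomes $\langle F,TF\rangle$. Here $F$ is the product over the face $\omega_j=0$, and $T$ resamples each remaining coordinate with probability proportional to its $j^{\mathrm{th}}$ rate. The operator $T$ is positive semidefinite and decreases as these probabilities increase.
\end{proof}

The next lemma combines the Cauchy--Schwarz inequality with random restrictions, in the manner of \cite{BKM4}, \cite{BKLM6}.

\begin{lemma}[Correlations are controlled by cubes]\label{control}
There is $t_0=t_0(\mu)>0$ such that $|\Lambda(f_1,\ldots,f_k)|\leq\|f_i\|_{s+1,t}$ for all $0<t\leq t_0$, all $i$, and all $1$-bounded $f_1,\ldots,f_k$.
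\end{lemma}

\begin{proof}
Take $i=1$ and $d:=k-1$, and index the directions by $j=2,\ldots,k$. Starting from $\mu$, for $j=2,\ldots,k$ in turn, take two conditionally independent copies of the current configuration, given the $j^{\mathrm{th}}$ components of all its points. Let $\rho$ be the law of the first components of the resulting $2^d$ points. The construction commutes with tensor powers, and at step $j$ the Cauchy--Schwarz inequality removes $f_j$. Hence
\begin{equation}\label{csd}
|\Lambda(f_1,\ldots,f_k)|^{2^d}\leq\E_{(x^\omega)\sim\rho^{\otimes n}}\prod_\omega\conj^{|\omega|}f_1(x^\omega).
\end{equation}
All marginals of $\rho$ are $\mu_1$. If $a,b\in S$ and $a_j=b_j$, then $\rho$ gives positive mass to the configuration equal to $a_1$ on $\omega_j=0$ and to $b_1$ on $\omega_j=1$.

Let $R_j$ be the Markov operator on $\Sigma_1$ that moves to $\Sigma_j$ according to $\mu$ and then moves back. It is positive semidefinite. It is irreducible, since a disconnected bipartite graph between $\Sigma_1$ and $\Sigma_j$ would give a non-trivial embedding in $\Z$. So its eigenvalues on functions of mean zero are at most $1-c$, for some $c>0$.

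Let $\rho_0$ choose $j$ uniformly, and place a pair drawn from the stationary coupling of $R_j$ on the faces $\omega_j=0$ and $\omega_j=1$. Then $\rho=\beta\rho_0+(1-\beta)\rho'$ for some $\beta\in(0,1)$ and some $\rho'$ with marginals $\mu_1$. Condition on the coordinates that use $\rho'$, on their values, and on the index $j$ chosen by each other coordinate. The average in \eqref{csd} becomes a box inner product of $2^d$ restrictions of $f_1$. Each direction is a conditionally independent square, so the Gowers--Cauchy--Schwarz inequality applies. With the AM--GM inequality, it bounds \eqref{csd} by the cube average of $f_1$ with rates $\beta/d$, in which direction $j$ applies $R_j$ in place of resampling.

Now $(1-r)\mathrm{Id}+rR_j\leq T_{cr}$ as positive semidefinite operators, and this order passes to tensor powers. Conditioning as in Lemma \ref{mono}, we can replace the directions one at a time by resampling at rate $c\beta/d$, without decreasing the average. Lemma \ref{mono} finishes the proof.
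\end{proof}

\begin{lemma}[Cubes with infinitesimal noise]\label{conv}
Let $\xi$ be an internal map from $\Omega$ to a compact metric space. The law of $(\xi(x^\omega))_{\omega\in\{0,1\}^d}$ converges weakly as $\max_jt_j\to0$, regardless of the relative sizes of the rates.
\end{lemma}

\begin{proof}
By the Stone--Weierstrass theorem it suffices to prove the convergence of $\E\prod_\omega g_\omega(x^\omega)$ for bounded real internal functions $g_\omega$. Let $a_j^0,a_j^1$, $1\leq j\leq d$, be independent uniform bits, and put $a^\omega:=(a_j^{\omega_j})_j$. For real numbers $(z_a)_{a\in\{0,1\}^d}$ consider
$$N(z):=\E\prod_\omega z_{a^\omega}\,g_{a^\omega}(x^\omega).$$
The proof of Lemma \ref{mono}, with $F$ also averaged over $a_j^0$, shows that $N(z)$ is non-increasing in each rate. It is bounded, so it converges for each $z$. As $N$ is a polynomial of degree $2^d$ in $z$, its coefficients converge. The monomial $\prod_az_a$ arises exactly when $a_j^0\neq a_j^1$ for all $j$. By reflection symmetry its coefficient is $2^{-d}\E\prod_\omega g_\omega(x^\omega)$.
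\end{proof}

\section{The correspondence principle}\label{corr}

Fix internal $1$-bounded functions $f_2,\ldots,f_k$, and define the \emph{dual function}
$$u(x_1):=\E\big(f_2(x_2)\cdots f_k(x_k)\,\big|\,x_1\big).$$
The unit disk is a continuous image of the Cantor set $\mathfrak B$. So there are internal maps $\xi^i:\Sigma_i^n\to\mathfrak B$ of which $u$ (for $i=1$) and $f_i$ (for $i\geq2$) are continuous functions. For $x\in S^n$ put $\xi(x):=(\xi^i(x_i))_{i\leq k}$.

Take two disjoint countably infinite sets of directions, called \emph{hidden} and \emph{visible}. Lemma \ref{conv}, applied to $(S,\mu)$, gives a random array $(\xi_v)$ indexed by the finite sets $v$ of directions. Its marginals on finite subcubes are the limiting laws in that lemma, and they satisfy the consistency axiom.

Let $K_i$ be the space of $\mathfrak B$-valued arrays indexed by finite sets of hidden directions, and let $K:=K_1\times\cdots\times K_k$. For a finite set $v$ of visible directions put
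$$\Xi_v=(\Xi_v^1,\ldots,\Xi_v^k):=(\xi_{v\cup w})_{w\text{ hidden}}\in K.$$
Let $\lambda^{[d]}$ be the law of $(\Xi_v)_{v\subset[d]}$, and $\lambda:=\lambda^{[0]}$.

The spaces $K_i$ are Cantor spaces, so locally constant functions are dense in $L^1$ of any measure on them. Such a function involves finitely many hidden directions. Once these have been sampled in $S^n$, it can be evaluated on the array $\Xi(x)$ of values of $\xi$ on the cube that they span at $x$. The component $\Xi^i(x)$ depends only on $x_i$ and the directions, and we also write it as $\Xi^i(x_i)$. We regard $u$ and $f_i$ as continuous functions on $K_1$ and $K_i$. The hidden directions are independent of $x$, so in the limit
\begin{equation}\label{dual}
u=\E_\lambda(f_2\cdots f_k\,|\,\Xi^1_\emptyset).
\end{equation}

\begin{lemma}[Conditional independence]\label{ci}
Let $A,B,C$ be disjoint finite sets of visible directions. If $G$ is a bounded function of $(\Xi^i_v)_{v\subset A\cup C}$, then $\E(G\,|\,(\Xi_v)_{v\subset B\cup C})$ is a function of $(\Xi_v^i)_{v\subset C}$. The same holds with $\Xi$ in place of $\Xi^i$.
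\end{lemma}

\begin{proof}
We may assume that $G$ is locally constant. Choose disjoint sets $A_1,A_2,\ldots$ of hidden directions not involved in $G$, each of size $|A|$. Let $G_r$ be $G$ with $A_r$ in the role of $A$. The sequence $(G_r)$ is exchangeable, so its averages converge in $L^2$ to a function $\bar G$ of $(\Xi^i_v)_{v\subset C}$. If $G'$ is a locally constant function of $(\Xi_v)_{v\subset B\cup C}$, then exchanging $A$ with $A_r$ gives $\E GG'=\E G_rG'$ for all large $r$. Hence $\E GG'=\E\bar GG'$.
\end{proof}

\begin{proposition}[Ergodic components]\label{comp}
There is a Borel map $\zeta$ from $K$ to a standard Borel space, constant on $\lambda^{[d]}$-almost every cube, with the following properties. For almost every $\zeta$, the conditional measures $\lambda_\zeta^{[d]}$ form a cubic coupling, and so do their projections to each $K_i$. The projection $\kappa=(\kappa^{[d]})_d$ of this coupling to $K_1$ is almost surely a function of $\Xi_\emptyset^1$.
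\end{proposition}

\begin{proof}
Let $M$ be the self-adjoint Markov operator on $L^2(\lambda)$ defined by $\lambda^{[1]}$. The arrays $\Xi_{\{1\}}$ and $\Xi_{\{2\}}$ are conditionally independent given $\Xi_\emptyset$, and by consistency their joint law is $\lambda^{[1]}$. So $M^2=M$, and $M$ is the conditional expectation given some Borel map $\zeta$. This map is constant on almost every edge, and $\lambda_\zeta^{[1]}=\lambda_\zeta\times\lambda_\zeta$.

Since $\zeta$ is a function of any one vertex, consistency and the identities of Lemma \ref{ci} pass to almost every component; it suffices to check countably many of them. This gives the axioms on $K$ and on each $K_i$. Finally, let $G$ be a function of $(\Xi_v^1)_{v\subset[d]}$. Then $\E(G|\zeta)=M\E(G|\Xi_\emptyset)$, which is a function of $\Xi_\emptyset^1$ by two applications of Lemma \ref{ci}.
\end{proof}

For a fixed component $\zeta$, let $\gamma:K\to Y$ and $\gamma_i:K_i\to X_i$ be the $s$-step nilspace factors given by Theorem \ref{cs}.

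\begin{lemma}[Factor maps]\label{factor}
There are fibrations $p_i:Y\to X_i$ with $\gamma_i=p_i\circ\gamma$ almost everywhere on $K$.
\end{lemma}

\begin{proof}
Let $F$ be continuous on $X_i$. By (N1), $F(c(0))$ is a uniform limit on $C^{s+1}(X_i)$ of sums of products $\prod_{\omega\neq0}F_\omega(c(\omega))$ of continuous functions. So $F\circ\gamma_i$ is orthogonal to every bounded function on $K$ of zero $U^{s+1}$ seminorm, and is therefore $\gamma$-measurable. Thus $\gamma_i=p_i\circ\gamma$ for a Borel map $p_i$ that preserves the Haar measures on cubes.

By the same approximation, $F(p_i(y))$ is almost everywhere a uniform limit of sums of averages of $\prod_{\omega\neq0}F_\omega(p_i(c(\omega)))$ over the cubes $c$ with $c(0)=y$. These averages are continuous in $y$: this follows from (N3) on approximating each $F_\omega\circ p_i$ in $L^1$ by continuous functions. Applying this to a countable separating family of $F$, we may take $p_i$ continuous. It is then a morphism, as Haar measures have full support.

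Suppose a character $\chi$ of $Z_j(X_i)$ vanishes on the image of $Z_j(p_i)$, and let $\theta$ be a $\chi$-coordinate. Then $\theta\circ p_i$ is a $0$-coordinate on $Y$, so $\|e(\theta)\|_{U^j}\neq0$ and $\chi=0$ by Lemma \ref{coord}. Hence $Z_j(p_i)$ is surjective.
\end{proof}

We also need limits of configurations other than cubes.

\begin{definition}[Patterns]\label{pattern}
A \emph{pattern} is a finite family $(z_\alpha)$ of jointly distributed $S$-valued random variables, each with law $\mu$. Choose a set $I$ and finitely many hidden directions, mutually disjoint and each of density $r$. Choose $x\sim\mu^{\otimes n}$, and an independent copy of the pattern in each coordinate of $I$. Let $x^\alpha$ be given by $z_\alpha$ on $I$ and by $x$ elsewhere. Take the limit of the law of $(\Xi(x^\alpha))_\alpha$, first along the ultrafilter in $m$ and then along a fixed ultrafilter as $r\to0$. This defines $K$-valued random variables $\Xi_\alpha$.

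A subfamily $(z_\omega)_{\omega\in\{0,1\}^d}$ is \emph{generic} if it has the law of one coordinate of a random cube. In that case $(\Xi_\omega)$ has law $\lambda^{[d]}$, by Lemma \ref{conv}.
\end{definition}

An additional independent variable forms a generic edge with every $z_\alpha$. So all the $\Xi_\alpha$ have the same value of $\zeta$. Conditionally on this value, a generic subfamily has law $\lambda_\zeta^{[d]}$. We write $\E_\zeta$ for the conditional expectation and $\|\cdot\|_{U^d,\zeta}$ for the seminorm of the component.

\begin{lemma}[Inequalities pass to components]\label{transfer}
Let $Z$ be a locally constant function of the $\Xi_\alpha$, let $G$ be locally constant on $K$, and let $(z_\omega)$ be a generic family of dimension $d$. Suppose that in the finite model of Definition \ref{pattern}, for every choice of $I$, of $x$ outside $I$ and of the hidden directions,
$$|\E Z|^{2^d}\leq\E\prod_\omega\conj^{|\omega|}G(\Xi(x^\omega)).$$
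Then $|\E_\zeta Z|\leq\|G\|_{U^d,\zeta}$ for almost every $\zeta$.
\end{lemma}

\begin{proof}
Adjoin an independent variable $z_*$, and let $w:K\to[0,1]$ be locally constant. Apply H\"older's inequality in the data that were held fixed, and pass to the limit. This gives
$$|\E\, w(\Xi_*)Z|^{2^d}\leq(\E w)^{2^d-1}\,\E\, w(\Xi_*)\prod_\omega\conj^{|\omega|}G(\Xi_\omega).$$
Let $w$ tend in $L^1(\lambda)$ to the indicator of an event $E$ depending on $\zeta$. We obtain $|\int_E\E_\zeta Z|^{2^d}\leq\P(E)^{2^d-1}\int_E\|G\|_{U^d,\zeta}^{2^d}$. Now take sets $E$ on which both integrands are nearly constant.
\end{proof}

\begin{corollary}[The nilspace factors are characteristic]\label{char}
For almost every $\zeta$, and all bounded Borel functions $G_i$ on $K_i$,
$$\E_\zeta\prod_{i=1}^kG_i=\E_\zeta\prod_{i=1}^k\E_\zeta(G_i|\gamma_i).$$
\end{corollary}

\begin{proof}
For $1$-bounded locally constant $G_i$, Lemma \ref{control} on $S^I$ and Lemma \ref{transfer} give $|\E_\zeta\prod_{i'}G_{i'}|\leq\|G_i\|_{U^{s+1},\zeta}$ for each $i$. For almost every $\zeta$ this holds for a countable dense family, and hence for all $1$-bounded Borel functions. Apply Theorem \ref{cs} to replace the $G_i$ one at a time.
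\end{proof}

\section{Bounded torsion}\label{torsion}

\subsection{The structure groups are independent up to torsion}

\begin{proposition}[Relations between characters are torsion]\label{coker}
The following holds for almost every $\zeta$. If $1\leq j\leq s$, and $\chi_i$ are characters of $Z_j(X_i)$ with $\sum_{i}\chi_i\circ Z_j(p_i)=0$, then $q\chi_i=0$ for all $i$.
\end{proposition}

\begin{proof}
By symmetry it suffices to prove $q\chi_1=0$. The pattern constructed below depends on $j$ but not on the characters, so only finitely many null sets of $\zeta$ are discarded.

\emph{Step 1: a random linear relation.} For $a,b\in S$ choose $n^{a,b}\in\Z^S$ with
$$\sum_{y\in S}n^{a,b}_y[y]=q(\mathbf e_{a_1}-\mathbf e_{b_1}),$$
in such a way that $n^{b,a}=-n^{a,b}$. The entries of $n^{a,b}$ sum to zero. So its positive and negative parts $n^+,n^-$ are multisets of the same size $|n^+|$. Let $a,b$ be independent with law $\mu$; then $\E n^+=\E n^-$. For a large integer $T$, pad both multisets to size $T$ with the same random elements, drawn from the probability measure $(T\mu-\E n^+)/(T-\E|n^+|)$. List each multiset in uniformly random order. We obtain variables $y^1,\ldots,y^T$ and $\tilde y^1,\ldots,\tilde y^T$, each with law $\mu$, such that
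\begin{equation}\label{rel}
\sum_l[y^l]-\sum_l[\tilde y^l]=q(\mathbf e_{a_1}-\mathbf e_{b_1}).
\end{equation}

\emph{Step 2: the pattern.} Let $\mathcal A$ be a finite family of variables of law $\mu$. It contains those of Step 1 and those introduced in Step 3, and finally a variable $z$ independent of all the others. Choose a label $\ell\in\{1,\ldots,j\}$ uniformly, and variables $v_\ell^0,v_\ell^1\sim\mu$, all independent of each other and of $\mathcal A$. For $\alpha\in\mathcal A$ and $\omega=(\omega_2,\ldots,\omega_j)\in\{0,1\}^{j-1}$, let the variable $(\alpha,\omega)$ equal $\alpha$ if $\ell=1$, and $v_\ell^{\omega_\ell}$ if $\ell\geq2$. This is our pattern.

Condition on $\zeta$. Let $\theta_i$ be a $\chi_i$-coordinate on $X_i$. We view $\theta_i\circ p_i\circ\gamma$ as a function on $K$, and denote it by $\theta_i$ again. Put
$$\langle\alpha\rangle_i:=\sum_\omega(-1)^{|\omega|}\theta_i(\Xi_{\alpha,\omega}).$$
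By Lemma \ref{factor}, this depends only on the $i^{\mathrm{th}}$ component of $\alpha$. Let $\mathcal L$ be the $\sigma$-algebra generated by the images in $Y^{(j-1)}$ of all the $\gamma(\Xi_{\alpha,\omega})$. Write $\equiv$ for equality modulo $\mathcal L$-measurable functions. By hypothesis $\sum_i\theta_i$ factors through $Y^{(j-1)}$, so
\begin{equation}\label{sumzero}
\sum_{i=1}^k\langle\alpha\rangle_i\equiv0\qquad(\alpha\in\mathcal A).
\end{equation}

\emph{Step 3: additivity.} Suppose $\alpha,\beta$ have law $\mu$ conditionally on an event $J$ and also on its complement. Write $(\alpha|\beta)$ for the variable equal to $\alpha$ on $J$ and to $\beta$ off $J$. We claim that, after enlarging $\mathcal A$,
\begin{equation}\label{swap}
\langle\alpha\rangle_i+\langle\beta\rangle_i\equiv\langle(\alpha|\beta)\rangle_i+\langle(\beta|\alpha)\rangle_i.
\end{equation}
This is trivial if $\P(J)\in\{0,1\}$. Otherwise take an independent $c\sim\mu$, and adjoin the nine variables $(\alpha'|\beta')$ with $\alpha',\beta'\in\{\alpha,\beta,c\}$. For $\alpha',\beta'\in\{\alpha,\beta\}$, the square with vertices $(\alpha'|\beta')$, $(c|\beta')$, $(\alpha'|c)$, $c$ combines with the variable $\omega$ to form a generic $(j+1)$-cube. By Lemma \ref{coord}(i),
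$$\langle(\alpha'|\beta')\rangle_i\equiv\langle(c|\beta')\rangle_i+\langle(\alpha'|c)\rangle_i-\langle c\rangle_i.$$
These four relations give \eqref{swap}.

Next let $(\alpha^l)_{l\leq N}$ be a tuple of variables of law $\mu$, and let $\pi$ be a uniform random permutation independent of the tuple. There is a fixed sequence of transpositions of which every permutation is a subproduct. So we can pass from $(\alpha^l)$ to $(\alpha^{\pi(l)})$ by swaps, each performed on an event determined by $\pi$. Conditionally on $\pi$, every entry at every stage has law $\mu$. Adjoining these entries and applying \eqref{swap} gives $\sum_l\langle\alpha^l\rangle_i\equiv\sum_l\langle\alpha^{\pi(l)}\rangle_i$.

Now suppose that the $i^{\mathrm{th}}$ components of two such tuples $(\alpha^l)$, $(\beta^l)$ always agree as multisets. Choose a matching $\pi_0$, as a function of the tuples, with $\beta_i^{\pi_0(l)}=\alpha_i^l$. Let $\pi$ be uniform and independent of both tuples. Then $\pi_0\pi$ is also uniform and independent of them, and $\beta_i^{\pi_0\pi(l)}=\alpha_i^{\pi(l)}$. Therefore
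\begin{equation}\label{add}
\sum_l\langle\alpha^l\rangle_i\equiv\sum_l\langle\beta^l\rangle_i.
\end{equation}
By \eqref{rel}, this applies for $i\geq2$ to $(y^l)$ and $(\tilde y^l)$. It applies for $i=1$ after appending $q$ copies of $b$ to the first tuple and $q$ copies of $a$ to the second. Summing over $i$ and using \eqref{sumzero}, we conclude that
\begin{equation}\label{key}
q\langle a\rangle_1\equiv q\langle b\rangle_1.
\end{equation}

\emph{Step 4: conclusion.} Let $\mathcal O$ consist of $(b,0)$, $(z,0)$ and all $(\alpha,\omega)$ with $\omega\neq0$. For $\alpha\neq z$, the family $\{\alpha,z\}\times\{0,1\}^{j-1}$ is a generic $j$-cube, all of whose vertices other than $(\alpha,0)$ lie in $\mathcal O$. By (N1), $\mathcal L$ is contained, up to null sets, in the $\sigma$-algebra generated by $(\Xi_o)_{o\in\mathcal O}$. So \eqref{key} shows that $e(q\theta_1(\Xi_{a,0}))$ is a function of $(\Xi_o)_{o\in\mathcal O}$.

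On the other hand, for all $1$-bounded Borel functions $G,G_o$ on $K$ we have
\begin{equation}\label{box}
\Big|\E_\zeta\, G(\Xi_{a,0})\prod_{o\in\mathcal O}G_o(\Xi_o)\Big|\leq\|G\|_{U^j,\zeta}.
\end{equation}
To see this, take locally constant functions and work in the finite model. Condition also on the labels, and on the strings $b$, $z$ and $v_\ell^1$. There remain $j$ independent blocks of variables: the rest of $\mathcal A$ on the coordinates with label $1$, and $v_\ell^0$ on those with label $\ell$, for each $\ell\geq2$. Every factor $G_o$ omits one of these blocks, so $j$ applications of the Cauchy--Schwarz inequality remove them all. As $a$ is independent of $(b,z)$, what remains is the average of $G$ over a generic $j$-cube. Lemma \ref{transfer} and density now give \eqref{box}.

If $G:=e(q\theta_1)$ had zero seminorm, \eqref{box} would make $G(\Xi_{a,0})$ orthogonal to itself. So its seminorm is non-zero, and $q\chi_1=0$ by Lemma \ref{coord}(ii).
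\end{proof}

\subsection{Periodicity}

A sequence $h:\{0,1,2,\ldots\}\to X$ in a nilspace is \emph{polynomial} if $\omega\mapsto h(|\omega|)$ is a cube in every dimension. Restricting to diagonals shows that $l\mapsto h(rl)$ is then polynomial for each $r\geq1$. By (N1), the polynomial sequences in $X^{(j)}$ above a given one in $X^{(j-1)}$ differ by the sequences $\sum_{i=0}^jz_i\binom li$ with $z_i\in Z_j(X)$.

At least one such lift exists. Indeed, lift $h(0),\ldots,h(j)$ arbitrarily. By (N1), in each dimension there is exactly one lifted cube that takes these values on the vertices of weight at most $j$. By uniqueness, these cubes are symmetric and compatible with each other.

\begin{definition}[Periodic functions]
A continuous function $F:X\to\C$ is \emph{periodic} if $F(h(Q))=F(h(0))$ for every polynomial sequence $h$ in $X$.
\end{definition}

\begin{proposition}[Conditional expectations are periodic]\label{per}
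Let $p:Y\to X$ be a fibration and $p':Y\to X'$ a morphism of $s$-step compact nilspaces. Put $N_j:=\ker Z_j(p)$, and suppose that $qZ_j(X')\subset Z_j(p')(N_j)$ for $1\leq j\leq s$. Then for every continuous $F'$ on $X'$, the function $\E(F'\circ p'\,|\,p)$ on $X$ has a periodic version.
\end{proposition}

\begin{proof}
For $x\in X^{(j)}$, the fibre of $p$ over $x$ is a principal $N_j$-bundle over the corresponding fibre at level $j-1$. Inductively, let $m_x$ be the unique $N_j$-invariant lift of the measure on that fibre. By uniqueness and compactness, $m_x$ depends continuously on $x$. At each level the measure $\int m_x\,dx$ is $Z_j(Y)$-invariant, so it is the Haar measure. Thus $F(x):=\int F'\circ p'\,dm_x$ is a continuous version of the conditional expectation.

Let $h$ be a polynomial sequence in $X$, and $Q_j:=q^{j(j+1)/2}$. For $0\leq j\leq s$ we construct a random polynomial sequence $h_j$ in $Y^{(j)}$ with these two properties:
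\begin{itemize}
\item[(a)] for each $l$, $h_j(l)$ has law $m_x$, where $x$ is the image of $h(Q_jl)$ in $X^{(j)}$;
\item[(b)] $p'\circ h_j$ is almost surely a constant sequence.
\end{itemize}
The case $j=s$ gives $F(h(0))=F(h(Q))$.

The case $j=0$ is trivial. Given $h_{j-1}$, lift it to a polynomial sequence $g$ in $Y^{(j)}$. Then $p(g(l))$ differs from the image of $h(Q_{j-1}l)$ by a polynomial of degree at most $j$ with coefficients in $Z_j(X)$. Since $Z_j(p)$ is surjective, we may adjust $g$ so that this difference vanishes. By (b),
$$p'(g(l))=p'(g(0))+R(l),\qquad R(l)=\sum_{i=1}^jz_i\binom li,\quad z_i\in Z_j(X').$$
For $1\leq i\leq j$, the identity $i\binom ri=r\binom{r-1}{i-1}$ shows that $q$ divides $\binom{q^jl}{i}$ for all $l$, because no prime divides $i$ more than $j-1$ times. So $\frac1q\binom{q^jl}i$ is an integer combination of the polynomials $\binom l{i'}$ with $i'\leq j$. By hypothesis it follows that $R(q^jl)=Z_j(p')(\tilde R(l))$ for some polynomial $\tilde R$ of degree at most $j$ with coefficients in $N_j$. Put
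$$h_j(l):=g(q^jl)-\tilde R(l)+z,$$
where $z$ is an independent Haar random element of $N_j$. All the choices can be made measurably, using Borel sections. Then (b) holds. The law of $h_j(l)$ is $N_j$-invariant, lives on the correct fibre, and projects to the law of $h_{j-1}(q^jl)$. This gives (a).
\end{proof}

\begin{lemma}[Periodic functions are sums of phases]\label{phases}
Let $X$ have finite rank, let $\varphi:W\to X$ be as in \textup{(N4)}, and let $F$ be periodic. If $g:\Sigma^n\to W$ has $j^{\mathrm{th}}$ component of degree at most $j$ for all $j$, then $F\circ\varphi\circ g$ is a linear combination of $O_W(1)$ functions $e(P/Q)$ with $\deg P\leq s$. The coefficients are bounded by $\|F\|_\infty$.
\end{lemma}

\begin{proof}
For $w,v\in W$ the sequence $l\mapsto\varphi(w+lv)$ is polynomial. So $F\circ\varphi$ is invariant under $QW$, and is a function on the finite group $W/QW=\prod_j(\Z/Q\Z)^{a_j}$. Expand it in characters of this group.
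\end{proof}

\begin{proposition}[Structure of the dual function]\label{struct}
For every $\eta>0$ there are $s$-step nilspaces $\bar X_1,\ldots,\bar X_R$ of finite rank, and $1$-bounded periodic functions $F_r$ on them, with the following property. For every $\eta'>0$ there are locally constant maps $w_r:K_1\to\{0,1\}$ and $\Phi_r:K_1\to\bar X_r$ such that
\begin{gather*}
\Big\|u-\sum_{r\leq R}w_r\cdot(F_r\circ\Phi_r)\Big\|_{L^2(\lambda)}\leq3\eta,\qquad \P\big(w_r(\Xi^1_\emptyset)\neq w_r(\Xi^1_{\{1\}})\big)\leq\eta',\\
\E\dist\big((\Phi_r(\Xi^1_v))_{v\subset[s+1]},\,C^{s+1}(\bar X_r)\big)\leq\eta'.
\end{gather*}
\end{proposition}

\begin{proof}
For a value $\kappa$ of the projected component, let $V_\kappa\subset L^2(\kappa^{[0]})$ consist of the functions $F\circ\Phi$ of the following kind. The map $\Phi$ is a Borel map from $K_1$ to an $s$-step nilspace of finite rank, it sends $\kappa^{[s+1]}$-almost every cube to a cube, and $F$ is periodic. Taking products of nilspaces shows that $V_\kappa$ is a linear space.

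Fix a typical $\zeta$, and let $u_\zeta:=\E_\zeta(f_2\cdots f_k\,|\,\Xi^1_\emptyset)$. We claim that $u_\zeta\in\overline{V_\kappa}$. Put $X':=X_2\times\cdots\times X_k$ and $p':=(p_2,\ldots,p_k)$. By Corollary \ref{char} and Lemma \ref{factor}, $u_\zeta=\E(F'\circ p'\,|\,p_1)\circ\gamma_1$, where $F'$ is a tensor product of bounded functions on $X_2,\ldots,X_k$. Up to a small $L^2$ error we may take these functions continuous. By (N4) and martingale convergence, we may also replace $p_1$ by its composition $p$ with a fibration from $X_1$ onto a nilspace of finite rank.

Suppose that a character $\chi'$ of $Z_j(X')$ vanishes on $Z_j(p')(\ker Z_j(p_1))$. Then $\chi'\circ Z_j(p')$ factors through $Z_j(p_1)$, so $q\chi'=0$ by Proposition \ref{coker}. By Pontryagin duality, $qZ_j(X')\subset Z_j(p')(\ker Z_j(p_1))$. Since $\ker Z_j(p_1)\subset\ker Z_j(p)$, Proposition \ref{per} applies and proves the claim.

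As $\kappa$ is a function of $\Xi^1_\emptyset$, \eqref{dual} shows that for almost every $\kappa$ we have $\langle u,G\rangle=\E(\langle u_\zeta,G\rangle\,|\,\kappa)$ for all $G\in L^2(\kappa^{[0]})$; it suffices to check a countable dense family. Taking $G\perp V_\kappa$ gives $u\in\overline{V_\kappa}$. We may use $1$-bounded $F$ in the approximations, by retracting onto the unit disk.

By (N4) there is a countable list of pairs $(\bar X,F)$ containing a dense set of $1$-bounded periodic functions on each nilspace of finite rank. For each $\bar X$, fix a countable family of locally constant maps $\Phi:K_1\to\bar X$ that is dense in measure for every Borel measure. Say that $(\bar X,F)$ \emph{serves} $\kappa$ if, for every rational $\eta'>0$, some $\Phi$ in this family has $\|u-F\circ\Phi\|_{L^2(\kappa^{[0]})}<\eta$ and sends $\kappa^{[s+1]}$ to within mean distance $\eta'/2$ of $C^{s+1}(\bar X)$. This is a measurable condition on $\kappa$, and almost every $\kappa$ is served.

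Choose finitely many pairs, serving disjoint sets $E_1,\ldots,E_R$ of total measure at least $1-\eta^2$. Given $\eta'$, let $\Phi_r$ be the first suitable map when $\kappa\in E_r$, and a constant otherwise. Let $w_r$ be the indicator of $\kappa\in E_r$. Since $\kappa$ is constant on almost every cube, these Borel maps satisfy the required bounds with room to spare. Approximate them by locally constant maps.
\end{proof}

\section{Proof of the main theorem}

Let $\Omega$ be built from $(\Sigma_1,\mu_1)$. Let $\Tor$ be the $\sigma$-algebra generated by $\I$ and the functions $e(P/Q)$, where $P$ is an internal $\Z/Q\Z$-valued polynomial of degree at most $s$. The products $g\cdot e(P/Q)$, with $g$ bounded and stable, span a dense subspace of $L^2(\Tor)$. We shall show that $u\in L^2(\Tor)$.

A map on $\Omega$ is \emph{piecewise polynomial} if there is a finite partition into internal stable sets, on each of which it agrees with an internal polynomial map. For maps into $W$ we require the $j^{\mathrm{th}}$ component to have degree at most $j$. The \emph{defect} of an internal map $\Phi$ into an $s$-step nilspace $X$ is
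$$\defect(\Phi):=\liminf_{N\to\infty}\E\dist\big((\Phi(x^\omega))_\omega,C^{s+1}(X)\big),$$
where the random cube has all rates equal to $1/N$.

\begin{theorem}[Local testability]\label{test}
Let $X$ have finite rank and let $\varphi:W\to X$ be as in \textup{(N4)}. For every $\eta>0$ there is $\eta'>0$ such that, if $\Phi:\Omega\to X$ is internal and $\defect(\Phi)\leq\eta'$, then $\E\dist(\Phi,\varphi\circ g)\leq\eta$ for some piecewise polynomial $g:\Omega\to W$.
\end{theorem}

The proof is in the appendix. For an internal function $f$ on $\Omega$, a set $I$ and a point $z$, let $f_{I,z}(x)$ be the value of $f$ at the point that agrees with $z$ on $I$ and with $x$ elsewhere. This is again a function on $\Omega$.

\begin{lemma}[Restrictions of the dual function]\label{restr}
Let $I$ have density $t\in(0,1)$ and let $z$ be random. Then $u_{I,z}\in L^2(\Tor)$ for almost every $(I,z)$.
\end{lemma}

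\begin{proof}
Let $\eta>0$, and apply Proposition \ref{struct} with $\eta'$ very small in terms of $\eta$ and the pairs $(\bar X_r,F_r)$. The maps $w_r,\Phi_r$ involve finitely many hidden directions. Sample these \emph{inside} $I$, each with overall rate $\tau$. Let $h$ denote the data consisting of $I$, $z$ and these directions. Put $w_{r,h}:=(w_r\circ\Xi^1)_{I,z}$ and $\Phi_{r,h}:=(\Phi_r\circ\Xi^1)_{I,z}$.

A random cube of rate $\tau'$ in the variable $x$ combines with the hidden directions to form a random cube with rates $\tau$ and $(1-t)\tau'$. So if $\tau$ is small, Lemma \ref{conv} and Fatou's lemma give
\begin{gather*}
\E_h\Big\|u_{I,z}-\sum_rw_{r,h}\cdot(F_r\circ\Phi_{r,h})\Big\|_2^2\leq10\eta^2,\\
\E_h\|w_{r,h}-\E(w_{r,h}|\I)\|_2^2\leq2\eta',\qquad\E_h\defect(\Phi_{r,h})\leq2\eta'.
\end{gather*}
Apply Markov's inequality, and then Theorem \ref{test} and Lemma \ref{phases}. If $\eta'$ is small enough, we find that $u_{I,z}$ lies within $O(\eta^{1/2})$ of $L^2(\Tor)$ for all $h$ in an internal set of measure $1-O(\eta)$. The projection of this set to the pairs $(I,z)$ is internal and has at least the same measure. Let $\eta\to0$.
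\end{proof}

The conclusion of Lemma \ref{restr} also holds for every bounded $\Tor$-measurable function. By approximation it suffices to check this for $e(P/Q)$, where it is clear, and for bounded stable $g$, where it follows from
$$\E_{I,z}\langle g_{I,z},T_\tau g_{I,z}\rangle=\langle g,T_{(1-t)\tau}g\rangle\to\|g\|_2^2\qquad(\tau\to0).$$

Let $v$ be an internal representative of $\frac12(u-\E(u|\Tor))$. It can be taken $1$-bounded, it is orthogonal to $L^2(\Tor)$, and almost all its restrictions lie in $L^2(\Tor)$. Fix $t\leq t_0$ with $(s+1)t<1$. In
$$\|v\|_{s+1,t}^{2^{s+1}}=\E_{I_1,\ldots,I_{s+1},y}\,\E_x\,v(x)\prod_{\omega\neq0}\conj^{|\omega|}v(x^\omega),$$
the function $x\mapsto v(x^\omega)$ is the restriction $v_{I,y}$ with $I=\bigcup_{j:\omega_j=1}I_j$. So for almost every choice of directions the product is $\Tor$-measurable, and the inner average vanishes. Thus $\|v\|_{s+1,t}=0$. By Lemma \ref{control},
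$$2\|v\|_2^2=\langle u,v\rangle=\Lambda(\bar v,f_2,\ldots,f_k)=0.$$
Hence $u\in L^2(\Tor)$.

Suppose now that Theorem \ref{main} fails for some $\eps>0$. For each $m$ choose a counterexample with $\delta=1/m$ and $D=m$, and form the internal functions $f_1,\ldots,f_k$. Then $|\E f_1u|\geq\eps$. Since $u\in L^2(\Tor)$, we have $\E f_1\,g\,e(P/Q)\neq0$ for some $1$-bounded internal stable $g$ and some internal $P$ of degree at most $s$. For a large fixed $D$, this remains true when $g$ is replaced by its part $L$ of degree at most $D$, and $\|L\|_2\leq1$. So for infinitely many $m$ the conclusion of the theorem holds with a fixed $D$ and a fixed $\delta>0$. This contradiction proves Theorem \ref{main}.

\begin{remark}
It would be interesting to have effective bounds, and to know when $P$ can be taken to be the first term of an exact relation $P_1(x_1)+\cdots+P_k(x_k)=0$ on $S^n$. We do not address these questions.
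\end{remark}

\appendix

\section{Proof of Theorem \ref{test}}

We first treat maps into a closed subgroup $A$ of $\T$, and let $s\geq0$ be arbitrary. Implied constants may depend on $s$, $\nu$ and $A$. Tests for polynomials on grids in the Hamming metric were analysed in \cite{ASS}. Our induction on $n$ is modelled on \cite{BKSSZ}. The passage from restrictions to a global polynomial is in the spirit of the agreement theorems of \cite{DS}, \cite{DFH} and the restriction inverse theorem of \cite{BKM4}. For maps from groups to nilspaces, stability was proved in \cite{CS2}.

Fix a letter $*\in\Sigma$. Every polynomial has a unique expansion in the monomials $\prod_{i\in U}1_{x(i)=a_i}$ with $a_i\neq*$. For $P$ of degree at most $s$, let $c(P)=(c_{\mathfrak m})$ be the vector of coefficients of the monomials $\mathfrak m$ with $|U|=s$. We write $\mathfrak m\subset I$ when $U\subset I$, and $\|c\|_I^2:=\sum_{\mathfrak m\subset I}|c_{\mathfrak m}|^2$. For real $P$, the norm $\|c(P)\|_{[n]}$ is comparable to the $L^2$ norm of the degree $s$ part of $P$. For real $g$, the Efron--Stein decomposition $g=\sum_Ug_U$ gives
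\begin{equation}\label{es}
\E|\partial^dg|^2=2^d\sum_U\P(U\text{ meets each of }I_1,\ldots,I_d)\,\|g_U\|_2^2.
\end{equation}

For the next two results fix a rate $0<t\leq1/(s+2)$, on which constants may depend. For $\psi:\Sigma^n\to A$ put
$$\Delta(\psi):=1-\|e(\psi)\|_{s+1,t}^{2^{s+1}}=\E(1-\cos2\pi\partial^{s+1}\psi),$$
which is comparable to $\E|\partial^{s+1}\psi|^2$. Let $d(\psi)$ be the $L^2$ distance from $\psi$ to the $A$-valued polynomials of degree at most $s$.

\begin{lemma}[Small functions]\label{small}
There is $\sigma>0$ with the following property. For every $\psi$ there is a real polynomial $\tilde P$ of degree at most $s$, with $\|\tilde P\|_2\leq\|\psi\|_2$ and with $\tilde P=0$ if $A$ is finite, such that
$$\|\psi-(\tilde P\bmod1)\|_2^2\ll\Delta(\psi)+\|\psi\|_2^{2+\sigma}.$$
Consequently, if $P$ has degree at most $s$ and $\|P\|_2$ is less than a small constant, then $\|c(P)\|_{[n]}\leq1$.
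\end{lemma}

\begin{proof}
Let $B:=\{|\psi|>2^{-s-3}\}$ if $A=\T$, and $B:=\{\psi\neq0\}$ if $A$ is finite. Then $\P(B)\ll\|\psi\|_2^2$. By \eqref{hyp}, two or more vertices of the cube lie in $B$ with probability $O(\|\psi\|_2^{2+\sigma})$. If $A$ is finite, then $\partial^{s+1}\psi\neq0$ whenever exactly one vertex lies in $B$, which gives the bound with $\tilde P=0$.

If $A=\T$, lift $\psi$ to $\tilde\psi$ with values in $[-\frac12,\frac12]$. When at most one vertex lies in $B$ we have $|\partial^{s+1}\tilde\psi|\leq\frac34$, and so $|\partial^{s+1}\tilde\psi|\leq3|\partial^{s+1}\psi|$. Hence $\E|\partial^{s+1}\tilde\psi|^2\ll\Delta(\psi)+\|\psi\|_2^{2+\sigma}$. By \eqref{es} we can take $\tilde P$ to be the part of $\tilde\psi$ of degree at most $s$.

If $\psi=P$ is a polynomial of small norm, then $\Delta(P)=0$, and subtracting $\tilde P$ at least halves the norm. Iterating, we see that $P$ is the reduction of a real polynomial of degree at most $s$ and norm at most $2\|P\|_2$. The last claim follows.
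\end{proof}

\begin{proposition}[Testing on a product space]\label{99}
We have $d(\psi)^2\ll\Delta(\psi)$.
\end{proposition}

\begin{proof}
We induct on $s$. The statement is trivial for $s=-1$, where the only polynomial is $0$. Applying Lemma \ref{small} to $\psi$ minus a nearest polynomial gives constants $c_0,C_0>0$ such that
\begin{equation}\label{boot}
d(\psi)\leq c_0\quad\Longrightarrow\quad d(\psi)^2\leq C_0\Delta(\psi).
\end{equation}
It suffices to find $c_1>0$ such that $\Delta(\psi)\leq c_1$ implies $d(\psi)\leq c_0$. We induct on $n$, the case $n=0$ being trivial.

Let $\psi_a$ be the restriction of $\psi$ to $x(n)=a$. By Lemma \ref{mono}, some $a$ has $\Delta(\psi_a)\leq\Delta(\psi)\leq c_1$. By induction on $n$ and \eqref{boot}, $d(\psi_a)^2\leq C_0c_1$. For any letter $b$, compare two cubes in which $n\in I_1$, which are the same except that the $n^{\mathrm{th}}$ coordinate takes the values $(a,a)$ in one and $(a,b)$ in the other. Both events have probability $\gg1$. The two values of $\partial^{s+1}\psi$ differ by an $s$-fold derivative of $\psi_b-\psi_a$, so $\E|\partial^s(\psi_b-\psi_a)|^2\ll c_1$.

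By induction on $s$, each $\psi_b-\psi_a$ is within $O(c_1^{1/2})$ of a polynomial $P_b$ of degree at most $s-1$. Since $\sum_b1_{x(n)=b}P_b$ has degree at most $s$, we get $d(\psi)\ll c_1^{1/2}$, with a constant independent of $n$ and $c_1$. This is at most $c_0$ when $c_1$ is small.
\end{proof}

Now let $s\geq1$. Say that coefficient vectors $c,c'$ are \emph{$M$-close on $I$} if $\|c-c'\|_{I\setminus B}^2\leq M$ for some set $B$ with $|B|\leq M$.

\begin{lemma}[Sampling coefficients]\label{samp}
Let $J$ have density $r\in(0,1)$, and let $\mathcal F$ be an event depending on $J$ of probability at least $\beta>0$.
\begin{itemize}
\item[(i)] There is a set $B$ of size $O_{r,\beta}(1)$ such that $\P(\mathcal F\,|\,U\subset J)\geq0.9\beta$ for all $U$ of size $s$ disjoint from $B$.
\item[(ii)] If $c,c'$ are $M$-close on $J$ whenever $\mathcal F$ holds, then they are $O_{r,\beta,M}(1)$-close on $[n]$.
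\end{itemize}
\end{lemma}

\begin{proof}
For disjoint sets $U$ the variables $1_{U\subset J}-r^s$ are orthogonal. If $U$ violates the bound in (i), its variable has inner product at least $\beta r^s/10$ in magnitude with $1_{\mathcal F}$. By Bessel's inequality, a maximal disjoint family of such $U$ has bounded size. Let $B$ be its union.

For (ii), let $B_J$ be the exceptional set for $J$. Add to $B$ the boundedly many $i$ with $\P(\mathcal F,\ i\in B_J)>\beta r^s/(4s)$. For $U$ disjoint from $B$ we then have $\P(\mathcal F,\ U\subset J\setminus B_J)\geq\beta r^s/2$. Averaging the hypothesis gives $\|c-c'\|^2_{[n]\setminus B}\leq2M/(\beta r^s)$.
\end{proof}

For internal $\psi:\Omega\to A$ put $\Delta_d(\psi):=\lim_{t\to0}\E(1-\cos2\pi\partial^d\psi)$, where all rates equal $t$. The limit exists by Lemma \ref{mono}.

\begin{proposition}[Removing the top degree]\label{top}
Let $s\geq1$ and $\eta>0$. If $\Delta_{s+1}(\psi)\leq\eta$, then $\Delta_s(\psi-P)\ll\eta$ for some piecewise polynomial $P:\Omega\to A$ of degree at most $s$.
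\end{proposition}

\begin{proof}
We may assume $\eta$ small. For a point $x$ and a set $I$, consider the subcube obtained by freezing $x$ outside $I$. Let $P_{x,I}$ be a polynomial of degree at most $s$ nearest to $\psi$ on this subcube, chosen as a function of the subcube, and let $c_{x,I}:=c(P_{x,I})$. By Proposition \ref{99} with rate $1/(s+2)$, there is $t\in(0,\frac12)$ such that
\begin{equation}\label{err}
\E_{x,I}|\psi(x)-P_{x,I}(x)|^2\ll\eta
\end{equation}
whenever $I$ has density at most $2t$. Below, only $M$ and constants with a subscript $t$ depend on $t$.

Let $I,J$ be independent of density $t$. Apply \eqref{err} to $I$ and to $I\cup J$. By Markov's inequality and Lemma \ref{small}, $\|c_{x,I}-c_{x,I\cup J}\|_I\leq1$ with probability $1-O(\eta)$. Let $x'$ be $x$ with the coordinates in $J$ resampled, so that $c_{x',I\cup J}=c_{x,I\cup J}$. Then with probability $1-O(\eta)$,
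\begin{equation}\label{agree}
\|c_{x,I}-c_{x,J}\|_{I\cap J}\leq2,\qquad\|c_{x,I}-c_{x',I}\|_I\leq2.
\end{equation}

\emph{Step 1: a global vector for each point.} Fix $x$ and $\mathfrak m$, and consider the law of $c_{x,J}(\mathfrak m)$ conditioned on $\mathfrak m\subset J$. Let $c_x(\mathfrak m)\in A$ be the centre of a smallest closed ball of mass at least $\frac12$. For every $a\in A$,
\begin{equation}\label{median}
\P\big(|c_{x,J}(\mathfrak m)-a|\geq\tfrac12|c_x(\mathfrak m)-a|\ \big|\ \mathfrak m\subset J\big)\geq\tfrac12.
\end{equation}
Indeed, if $|c_x(\mathfrak m)-a|$ is at least twice the radius, then every point of the ball qualifies. Otherwise \eqref{median} follows from the minimality of the radius.

Call $(x,I)$ \emph{good} if the first bound in \eqref{agree} holds with probability at least $0.9$ in $J$. This has probability $1-O(\eta)$. For good $(x,I)$, apply Lemma \ref{samp}(i) to that event, and \eqref{median} with $a=c_{x,I}(\mathfrak m)$. For $\mathfrak m\subset I\setminus B$, both events hold with conditional probability at least $0.3$. Averaging the square of the first bound in \eqref{agree} gives
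$$0.3\,t^s\cdot\tfrac14\|c_x-c_{x,I}\|^2_{I\setminus B}\leq4.$$
So $c_x$ and $c_{x,I}$ are $O_t(1)$-close on $I$.

Write $c\sim c'$ if $c,c'$ are $M$-close on $[n]$ for some finite $M$. This is an equivalence relation on internal vectors. For pairs $(x,x')$ of total probability $1-O(\eta)$, at least half of the sets $I$ are good for both points and satisfy the second bound in \eqref{agree}. By Lemma \ref{samp}(ii),
\begin{equation}\label{equiv}
\P(c_x\sim c_{x'})\geq1-O(\eta).
\end{equation}

\emph{Step 2: finitely many vectors suffice.} Let $A_1,A_2,\ldots$ be the classes of positive measure of the relation $c_x\sim c_y$ on $\Omega$. Let $E$ be an internal set equal almost everywhere to the complement of their union. We claim that $\P(x,x'\in E,\ c_x\sim c_{x'})=0$.

Let $I'$ have density $\frac12$, and define
$$\Gamma(c,c'):=\E_{I'}\prod_{\mathfrak m\subset I'}\frac{2+\cos2\pi(c_{\mathfrak m}-c'_{\mathfrak m})}{3}.$$
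Each factor lies between $\exp(-C|c_{\mathfrak m}-c'_{\mathfrak m}|^2)$ and $\exp(-|c_{\mathfrak m}-c'_{\mathfrak m}|^2/C)$ for an absolute constant $C$. So $\Gamma(c,c')$ has positive standard part if $c\sim c'$, and the converse follows from Lemma \ref{samp}(ii). Moreover $\Gamma(c,c')=\E_{I',\vartheta}V_cV_{c'}$, where the $\vartheta_{\mathfrak m}\in\T$ are independent and uniform, and
$$V_c:=\prod_{\mathfrak m\subset I'}\sqrt{2/3}\,\big(1+\cos2\pi(\vartheta_{\mathfrak m}+c_{\mathfrak m})\big)\geq0.$$
By \eqref{hyp} and interpolation, $\langle g,T_tg\rangle\leq\|g\|_1^{2\alpha}\|g\|_2^{2-2\alpha}$ for some $\alpha=\alpha(t,\nu)\in(0,1)$. Apply this to $g(x):=1_E(x)V_{c_x}$, and average over $I',\vartheta$ using H\"older's inequality and $\E V_c^2=1$. We obtain
$$\E\,1_E(x)1_E(x')\Gamma(c_x,c_{x'})\leq\big(\E\,1_E(x)1_E(y)\Gamma(c_x,c_y)\big)^{\alpha},$$
where $y$ is independent of $x$. The right side is zero, because almost every point of $E$ has a null class. This proves the claim.

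Put $w_i:=\E(1_{A_i}|\I)$. By the claim and \eqref{equiv}, for some finite $R$,
$$\sum_{i\leq R}\|w_i\|_2^2\geq\sum_{i\leq R}\langle1_{A_i},T_t1_{A_i}\rangle\geq1-O(\eta).$$
Let $i(x)\leq R$ be an internal stable function that maximises $w_i(x)$ almost everywhere. As $\sum_iw_i\leq1$, we have $\P(x\in A_{i(x)})=\E\max_{i\leq R}w_i\geq1-O(\eta)$. Choose a point $y_i\in A_i$ and a polynomial $P_i$ with $c(P_i)=c_{y_i}$. Put $P(x):=P_{i(x)}(x)$.

\emph{Step 3: the derivative.} Sample an $s$-cube of rate $\tau t$ at $x$ by choosing $I$, and then directions of rate $\tau$ inside $I$. With probability $1-O(\eta)-o_{\tau\to0}(1)$, the pair $(x,I)$ is good, $x\in A_{i(x)}$, and the index $i$ is constant on the cube. In that case $c_{x,I}$ and $c(P_i)$ are $M$-close on $I$ for some finite $M$, and
$$|\partial^s(\psi-P)|\leq\sum_\omega|\psi(x^\omega)-P_{x,I}(x^\omega)|+|\partial^s(P_{x,I}-P_i)|.$$
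The sum has mean square $O(\eta)$ by \eqref{err}. For the last term, fix $i$, and a subcube on which $c_{x,I}$ and $c(P_i)$ are $M$-close with exceptional set $B$. With probability $1-O(M\tau)$ no direction meets $B$, and then only the monomials of degree $s$ that avoid $B$ contribute. Lifting their coefficients to $[-\frac12,\frac12]$ and using \eqref{es}, we find that the last term has mean square $O(M\tau)$ on this subcube. There are finitely many $i$, so by dominated convergence its total contribution tends to $0$ with $\tau$.
\end{proof}

If $\Delta_1(\psi)$ is small, then $e(\psi)$ is close in $L^2$ to $\E(e(\psi)|\I)$. Rounding to a finite net in $A$ shows that $\psi$ is close to a piecewise constant map. Combining this with repeated use of Proposition \ref{top} gives the following statement:
\begin{itemize}
\item[($*$)] if $\Delta_{s+1}(\psi)$ is small enough in terms of $\eta$, then $\psi$ is within $\eta$ in $L^2$ of a piecewise polynomial of degree at most $s$.
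\end{itemize}
Every compact abelian Lie group is a finite product of closed subgroups of $\T$, so ($*$) extends to such groups, with the hypothesis imposed on each factor.

\begin{proof}[Proof of Theorem \ref{test}]
We induct on $s$, the case $s=0$ being trivial. Write $o(1)$ for a quantity that tends to $0$ with $\defect(\Phi)$, at a rate depending only on $X$, $\varphi$ and $\nu$. The projection of $\Phi$ to $X^{(s-1)}$ has defect $o(1)$, as one sees by passing to a face. By induction there is a piecewise polynomial $g'$ with values in $W_1\times\cdots\times W_{s-1}$ such that $\Phi$ and $\Psi:=\varphi(g',0)$ have projections to $X^{(s-1)}$ at mean distance $o(1)$.

Let $\psi(x)\in Z_s(X)$ minimise $\dist(\Phi(x),\Psi(x)+\psi(x))$. The minimum is a continuous function of the two points, and vanishes when their projections agree. By compactness its mean is $o(1)$. Hence $\defect(\Psi+\psi)=o(1)$.

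As the rate tends to $0$, the probability that $\Psi$ sends a random cube to a cube tends to $1$. By (N1) and compactness, if $c\in C^{s+1}(X)$ and $c+z$ is close to $C^{s+1}(X)$, then the alternating sum of $z\in Z_s(X)^{\{0,1\}^{s+1}}$ is small. So $\partial^{s+1}\psi$ has mean size $o(1)$ along a sequence of rates tending to $0$. By ($*$), $\psi$ is within $o(1)$ of a piecewise polynomial of degree at most $s$. Lift the coefficients of this polynomial through the surjection $W_s\to Z_s(X)$ to obtain $g_s:\Omega\to W_s$. Then $g:=(g',g_s)$ is piecewise polynomial, and $\E\dist(\Phi,\varphi\circ g)=o(1)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASS} P. Amireddy, S. Srinivasan, M. Sudan, \emph{Low-degree testing over grids}, RANDOM 2023.

\bibitem{ACS} O. Antol\'in Camarena, B. Szegedy, \emph{Nilspaces, nilmanifolds and their morphisms}, arXiv:1009.3825.

\bibitem{BTZ} V. Bergelson, T. Tao, T. Ziegler, \emph{An inverse theorem for the uniformity seminorms associated with the action of $\F_p^\infty$}, Geom. Funct. Anal. \textbf{19} (2010), 1539--1596.

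\bibitem{BKLM6} A. Bhangale, S. Khot, Y. P. Liu, D. Minzer, \emph{On approximability of satisfiable $k$-CSPs: VI}, preprint, 2024.

\bibitem{BKLM7} A. Bhangale, S. Khot, Y. P. Liu, D. Minzer, \emph{On approximability of satisfiable $k$-CSPs: VII}, preprint, 2024.

\bibitem{BKM1} A. Bhangale, S. Khot, D. Minzer, \emph{On approximability of satisfiable $k$-CSPs: I}, STOC 2022.

\bibitem{BKM4} A. Bhangale, S. Khot, D. Minzer, \emph{On approximability of satisfiable $k$-CSPs: IV}, STOC 2024.

\bibitem{BKSSZ} A. Bhattacharyya, S. Kopparty, G. Schoenebeck, M. Sudan, D. Zuckerman, \emph{Optimal testing of Reed--Muller codes}, FOCS 2010.

\bibitem{Bou} J. Bourgain, \emph{Estimation of certain exponential sums arising in complexity theory}, C. R. Math. Acad. Sci. Paris \textbf{340} (2005), 627--631.

\bibitem{Can1} P. Candela, \emph{Notes on nilspaces: algebraic aspects}, Discrete Anal. 2017, Paper No. 15.

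\bibitem{Can2} P. Candela, \emph{Notes on compact nilspaces}, Discrete Anal. 2017, Paper No. 16.

\bibitem{CGS} P. Candela, D. Gonz\'alez-S\'anchez, B. Szegedy, \emph{Free nilspaces, double-coset nilspaces, and Gowers norms}, arXiv:2305.11233.

\bibitem{CS} P. Candela, B. Szegedy, \emph{Nilspace factors for general uniformity seminorms, cubic exchangeability and limits}, Mem. Amer. Math. Soc. \textbf{287} (2023); arXiv:1803.08758.

\bibitem{CS2} P. Candela, B. Szegedy, \emph{Regularity and inverse theorems for uniformity norms on compact abelian groups and nilmanifolds}, J. Reine Angew. Math. \textbf{789} (2022), 1--42.

\bibitem{DFH} I. Dinur, Y. Filmus, P. Harsha, \emph{Analyzing Boolean functions on the biased hypercube via higher-dimensional agreement tests}, SODA 2019.

\bibitem{DS} I. Dinur, D. Steurer, \emph{Direct product testing}, CCC 2014.

\bibitem{GRS} F. Green, A. Roy, H. Straubing, \emph{Bounds on an exponential sum arising in Boolean circuit complexity}, C. R. Math. Acad. Sci. Paris \textbf{341} (2005), 279--282.

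\bibitem{JST} A. Jamneshan, O. Shalom, T. Tao, \emph{The structure of totally disconnected Host--Kra--Ziegler factors, and the inverse theorem for the $U^k$ Gowers uniformity norms on finite abelian groups of bounded torsion}, arXiv:2303.04860.

\bibitem{JST2} A. Jamneshan, O. Shalom, T. Tao, \emph{Polynomial towers and inverse Gowers theory for bounded-exponent groups}, arXiv:2601.00961.

\bibitem{Mil} L. Mili\'cevi\'c, \emph{A quasipolynomial inverse theorem for the $U^k(\F_p^n)$ norm in the high characteristic}, arXiv:2609.33733.

\bibitem{Minzer} D. Minzer, \emph{The lens of Abelian embeddings}, arXiv:2602.22183.

\bibitem{Mossel} E. Mossel, \emph{Gaussian bounds for noise correlation of functions}, Geom. Funct. Anal. \textbf{19} (2010), 1713--1756.

\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge Univ. Press, 2014.

\bibitem{TZ} T. Tao, T. Ziegler, \emph{The inverse conjecture for the Gowers norm over finite fields via the correspondence principle}, Anal. PDE \textbf{3} (2010), 1--20.

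\bibitem{TZ2} T. Tao, T. Ziegler, \emph{The inverse conjecture for the Gowers norm over finite fields in low characteristic}, Ann. Comb. \textbf{16} (2012), 121--188.

\end{thebibliography}
\end{document}
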